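\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\x}{\mathbf x}
\newcommand{\one}{\mathbf 1}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\ceil}[1]{\lceil #1\rceil}
\DeclareMathOperator{\Mon}{Mon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\init}{in}
\DeclareMathOperator{\poly}{poly}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{reptheorem}[1]{\medskip\noindent\textbf{Theorem~\ref{#1}} (restated)\textbf{.}\itshape}{\par\medskip}

\title{Hitting-sets for Read-$k$ Oblivious Branching Programs\\ in Unknown Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

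\begin{document}
\maketitle

\begin{abstract}
We give a quasi-polynomial time blackbox identity test for multilinear polynomials computed by read-$k$ oblivious algebraic branching programs, for every constant $k$. For $n$ variables and width $w$, the hitting-set has size $w^{2^{O(k)}\log^6 n}$. It works over every field and for every order of reading. The best previous test for this class, due to Anderson, Forbes, Saptharishi, Shpilka and Volk (CCC 2016), takes time $2^{\tilde O(n^{1-1/2^{k-1}})}$ for polynomial width and needs to know the order.

Without multilinearity, we get a hitting-set of size $2^{\tilde O(n^{1-1/k})}$ for polynomial width and degree. This answers the question of Anderson et al.\ whether the knowledge of the order can be dispensed with. It also improves their exponent for every $k\ge3$.

Both proofs adapt the basis isolation technique of Agrawal, Gurjar, Korwar and Saxena, which was designed for programs that read each variable once. The main new step is to carry out its rounds for a random monomial, in the analysis only. This shows that a multilinear read-$k$ program whose monomials are far from each other has few monomials.
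\end{abstract}

\section{Introduction}

{\em Polynomial Identity Testing} (PIT) asks whether a given algebraic computation produces the zero polynomial. Evaluation at a random point solves the problem \cite{Sch80,Zip79}, and the challenge is to do without randomness. A {\em whitebox} test may inspect the computation. A {\em blackbox} test may only evaluate it, and so amounts to a {\em hitting-set}: a list of points on which no nonzero polynomial of the class vanishes identically. See \cite{SY10} for a survey.

An {\em oblivious algebraic branching program} (ABP) of width $w$ is a product of $w\times w$ matrices, each depending on a single variable. It is {\em read-$k$} if no variable is used by more than $k$ of the matrices. When $k$ is unrestricted, the model captures general ABPs. At the other end, $k=1$ gives the read-once oblivious ABPs (ROABPs), which are well understood. They have a polynomial time whitebox test \cite{RS05} and quasi-polynomial hitting-sets when the variable order is known \cite{FS13}. After the work of \cite{ASS13,FSS14}, Agrawal, Gurjar, Korwar and Saxena \cite{AGKS15} obtained hitting-sets of size $(nwd)^{O(\log n)}$ for unknown order, where $d$ bounds the individual degree. Their technique is called {\em basis isolation}.

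Much less is known once a variable may be read twice. Anderson, Forbes, Saptharishi, Shpilka and Volk \cite{AFSSV18} proved a width lower bound of $\exp(n/k^{O(k)})$ for read-$k$ oblivious ABPs. For constant $k$ and polynomial $w$ and $d$, they also gave a test running in time $2^{\tilde O(n^{1-1/2^{k-1}})}$, provided that it is told the order in which the variables are read. They left open both a faster test and a fully blackbox one. To our knowledge their bound has remained the best, even when the output is multilinear.

Quasi-polynomial hitting-sets were known for two subclasses. One is the sum of constantly many ROABPs, by Gurjar, Korwar, Saxena and Thierauf \cite{GKST17}. The other is the multilinear read-$k$ formula, by Anderson, van Melkebeek and Volkovich \cite{AMV15}; see \cite{KST26} for recent work on bounded-read formulas. A read-$k$ program is less constrained than either. Each of its paths may pick up a variable at a different read, so a single program can mix exponentially many variable orders.

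Our first result is a quasi-polynomial hitting-set in the multilinear case. Throughout, $n,w\ge2$ and logarithms are to base $2$.

\begin{theorem}\label{thm:ml}
Over any field, there is a $w^{2^{O(k)}\log^6 n}$-time hitting-set for the $n$-variate multilinear polynomials computed by width-$w$ read-$k$ oblivious ABPs of unknown order.
\end{theorem}

Only the output has to be multilinear. The program may create higher powers and cancel them. For polynomial width, the bound is quasi-polynomial for $k=O(\log\log n)$, and it is $2^{n^{o(1)}}$ for $k=o(\log n)$.

Our second result removes the restriction on the degree, at the price of a larger hitting-set.

\begin{theorem}\label{thm:gen}
Over any field, there is an $(nd)^{O(k^2n^{1-1/k}\log(kn)\log w)}$-time hitting-set for the $n$-variate polynomials of individual degree at most $d$ computed by width-$w$ read-$k$ oblivious ABPs of unknown order.
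\end{theorem}

Thus the order need not be known, and the exponent $1-1/2^{k-1}$ of \cite{AFSSV18} drops to $1-1/k$. We do not obtain a quasi-polynomial bound beyond the multilinear case. Section~\ref{sec:disc} identifies the step that fails.

Theorem~\ref{thm:ml} has two further consequences, proved in Section~\ref{sec:cor}. For read-$k$ formulas with multilinear output, it gives hitting-sets of size $2^{2^{O(k)}\log^7n}$, whereas the bound of \cite{AMV15} is $n^{k^{O(k)}+O(k\log n)}$. It also derandomizes, in quasi-polynomial time, the equivalence test of Blum, Chandra and Wegman \cite{BCW80} for those boolean read-once branching programs whose paths all fit into a read-$k$ schedule.

\paragraph{Technique.}
Basis isolation proceeds in rounds. In each round, a rank bound shows that only a short list of monomials in a segment of the program still matters. A small weight function separates the candidates formed from two adjacent lists, and the segments double in length. The argument of \cite{AGKS15} relies on the segments having disjoint variables, which fails for $k\ge2$.

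We keep this cycle of a rank bound, a short list and a hash, but apply it to the monomials of the output. We fix weights under which two monomials can tie only if they differ in many variables. We keep the terms of minimum weight, shift all variables by $1$, and repeat. If few monomials survive one round, then those of the next round involve few variables.

For Theorem~\ref{thm:gen}, we group together the variables that are read in the same segments. The rank bound gives a short list for each group, and we double the segments as in \cite{AGKS15}.

For Theorem~\ref{thm:ml}, we need lists for much larger groups. Such a list depends on the rest of the monomial, so there may be exponentially many lists, too many to hash explicitly. We therefore run the rounds of basis isolation inside the proof. We follow one random monomial, and the hash consists of revealing a few random coordinates of it. The result is that almost every surviving monomial is determined by a small fraction of its coordinates. So few monomials survive, and the degree halves in each round.

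Several ingredients are borrowed. The rank measure goes back to Nisan \cite{Nis91}, and its use for read-$k$ programs, with a third set of variables treated as constants, is from \cite{AFSSV18}. Finding separated sets of variables in an oblivious program is a classical device \cite{AM88,BRS93}. Fenner, Gurjar and Thierauf \cite{FGT16} used weights that rule out short differences and then passed to the minimum-weight face. The effect of a shift on a sparse polynomial was studied in \cite{ASS13,FSS14,For15}, and shifts by isolating weights in \cite{GKST17,FGS18}. Our weights are in the style of Klivans and Spielman \cite{KS01}.

\section{Preliminaries}

\paragraph{Hitting-set.}
A {\em $t$-time hitting-set} for a class of polynomials is a set of points, constructible in time $t$, such that each nonzero member of the class is nonzero at one of them. If the field $\F$ is too small, the points may come from an extension of degree $O(\log t)$.

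\subsection{Notation}
We write $[n]=\{1,\dots,n\}$ and identify the variable $x_i$ with its index $i$. A monomial $\x^e$ is identified with its exponent vector $e$, so multilinear monomials are points of $\{0,1\}^n$. The {\em support} of $e$ is $\supp(e)=\{i\mid e_i\ne0\}$. The set of monomials with nonzero coefficient in $f$ is $\Mon(f)$. The all-ones vector is $\one$.

A set of monomials is {\em $N$-separated} if any two of them differ in more than $N$ coordinates.

For $\omega\in\Z^n$, the {\em weight} of $e$ is $\omega(e)=\sum_i\omega_ie_i$. The {\em initial form} $\init_\omega(f)$ of a nonzero polynomial $f$ is the sum of its terms of minimum weight.

\subsection{Read-$k$ Oblivious Branching Programs}
A {\em read-$k$ schedule} is a sequence $\sigma=(\sigma_1,\dots,\sigma_L)$ over $[n]$ in which each index occurs at least once and at most $k$ times. A width-$w$ oblivious ABP with schedule $\sigma$ computes
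\[
f=u^\top M_1(x_{\sigma_1})M_2(x_{\sigma_2})\cdots M_L(x_{\sigma_L})\,v,
\]
where $u,v\in\F^w$ and $M_\ell$ is a $w\times w$ matrix of univariate polynomials. An unread variable can be given an identity matrix, so requiring one occurrence loses nothing.

Let $A,B\subseteq[n]$ be disjoint. Form the matrix whose rows are indexed by the monomials in $A$ and whose columns are indexed by the monomials in $B$. Its entries are the corresponding coefficients of $f$, which are polynomials in the remaining variables. Let $\rank_{A,B}(f)$ be its rank over the field of rational functions in those variables.

We say that {\em $t$ cuts separate $A$ from $B$} if $\sigma$ can be cut into at most $t+1$ intervals, none of which contains both an index of $A$ and an index of $B$.

\begin{definition}[Narrow polynomial]
Fix $\sigma$ and $w$. A polynomial $f$ is {\em narrow} if $\rank_{A,B}(f)\le w^t$ whenever $t$ cuts separate $A$ from $B$.
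\end{definition}

This is the only property of the model that we use.

\begin{lemma}\label{lem:narrow}
Fix $\sigma$ and $w$.
\begin{enumerate}
\item[(a)] A polynomial computed by a width-$w$ oblivious ABP with schedule $\sigma$ is narrow.
\item[(b)] If $f\ne0$ is narrow, then so are $f(\one+\x)$ and $\init_\omega(f)$, for every $\omega\in\Z^n$.
\item[(c)] Let $f$ be narrow and multilinear, and let $Q$ be a subcube of $\{0,1\}^n$. Then the sum of the terms of $f$ with monomial in $Q$ is narrow.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Expand the matrix product at the cuts. This writes $f$ as a sum of at most $w^t$ products, with one factor for each interval. Every factor is free of $A$ or free of $B$. Hence every product has rank at most $1$.

(b) Shifting the variables of $A$ and $B$ performs invertible row and column operations. Shifting the other variables applies a field automorphism to the entries. So the rank is unchanged.

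Next, let $\mu$ be the minimum weight in $f$, and let $\tau$ be a new variable. The polynomial $\tau^{-\mu}f(\tau^{\omega_1}x_1,\dots,\tau^{\omega_n}x_n)$ has the same ranks over $\F(\tau)$ as $f$. It is a polynomial in $\tau$ whose value at $\tau=0$ is $\init_\omega(f)$. A minor that vanishes identically also vanishes at $\tau=0$.

(c) We may assume that $Q$ meets $\Mon(f)$. Give weight $1$ to the coordinates that $Q$ fixes to $0$, weight $-1$ to those that it fixes to $1$, and weight $0$ to the others. The required sum is the initial form for these weights.
\end{proof}

\begin{observation}\label{obs:collide}
Suppose that $\rank_{A,B}(g)\le K$ and that the monomials of $g$ have more than $K$ distinct restrictions to $A$. Then two monomials of $g$ agree on $B$ and differ on $A$.
\end{observation}
\begin{proof}
The matrix has more than $K$ nonzero rows. If no column had two nonzero entries, these rows would be linearly independent.
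\end{proof}

\subsection{Kronecker Map}
One fixed weight function will serve in all rounds.

\begin{lemma}[Weights]\label{lem:weights}
Given $n$, $d$ and $N$, one can compute positive integers $\omega_1,\dots,\omega_n\le(nd)^{O(N)}$ with the following property. Any two distinct vectors in $\{0,\dots,d\}^n$ that differ in at most $N$ coordinates have different weights.
\end{lemma}
\begin{proof}
We may assume $N\le n$. Take a prime $P$ with $\max(n,d)<P\le2\max(n,d)$. Put $\Gamma=NdP$ and
\[
\omega_i=\sum_{j=0}^{N-1}(i^j\bmod P)\,\Gamma^j .
\]
Then $1\le\omega_i\le\Gamma^N$. Let $D$ be the difference of two vectors as in the statement, and suppose $\omega(D)=0$. The integers $c_j=\sum_iD_i\,(i^j\bmod P)$ satisfy $\abs{c_j}<\Gamma$ and $\sum_jc_j\Gamma^j=0$. The first nonzero $c_j$ would be divisible by $\Gamma$, so all of them vanish. Modulo $P$, this is a Vandermonde system with $N$ equations in the at most $N$ nonzero entries of $D$. Hence $D\equiv0\pmod P$. As $\abs{D_i}<P$, we get $D=0$, a contradiction.
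\end{proof}

From now on, $\omega$ denotes these weights, for parameters $d$ and $N$ to be specified.

\section{Isolating and shifting}

Let $f$ be a nonzero narrow polynomial of individual degree at most $d$. Define
\begin{equation}\label{eq:seq}
g_1=\init_\omega(f),\qquad g_{j+1}=\init_\omega\bigl(g_j(\one+\x)\bigr).
\end{equation}
Every $g_j$ is nonzero and has individual degree at most $d$. It is narrow by Lemma~\ref{lem:narrow}, and $\Mon(g_j)$ is $N$-separated by Lemma~\ref{lem:weights}. We first show that it suffices to reach a single term.

\begin{lemma}[Generator]\label{lem:gen}
Suppose that $g_j$ is a single term for some $j\le R$. Then $f$ remains nonzero after the substitution
\[
x_i=u_1^{\omega_i}+u_2^{\omega_i}+\dots+u_R^{\omega_i}\qquad(i\in[n]).
\]
Consequently, there is an $(nd)^{O(NR)}$-time hitting-set for all such $f$.
\end{lemma}
\begin{proof}
If $g_j$ is a single term, then $g_j(\one+\x)$ has a nonzero constant term. As the weights are positive, all later polynomials in \eqref{eq:seq} are nonzero constants. So $g_R(\one)\ne0$.

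Write $u^\omega=(u^{\omega_1},\dots,u^{\omega_n})$. Let $f_0=f$ and $f_j=g_j(\one+\x)$, so that $g_j=\init_\omega(f_{j-1})$. We show by downward induction on $j$ that $f_j(\sum_{\ell>j}u_\ell^\omega)\ne0$. For $j=R$ this says $g_R(\one)\ne0$.

For the step, substitute $u_j=\tau$ and $u_\ell=\tau v_\ell$ for $\ell>j$ in $f_{j-1}(\sum_{\ell\ge j}u_\ell^\omega)$. The $i$-th argument becomes $\tau^{\omega_i}(1+\sum_{\ell>j}v_\ell^{\omega_i})$. Let $\mu$ be the minimum weight in $f_{j-1}$. The coefficient of $\tau^\mu$ in the result is
\[
g_j\Bigl(\one+\sum_{\ell>j}v_\ell^\omega\Bigr)=f_j\Bigl(\sum_{\ell>j}v_\ell^\omega\Bigr),
\]
which is nonzero by induction. The case $j=0$ is the claim.

After the substitution, $f$ has $R$ variables and degree at most $\Delta=nd\max_i\omega_i$. So it is nonzero somewhere on any grid with $\Delta+1$ values per variable.
\end{proof}

Next, we show that a short list of monomials in one round forces small supports in the next. This is a form of a known fact about shifts of sparse polynomials (see \cite{For15}). We give a proof that works in every characteristic.

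\begin{lemma}[Shift]\label{lem:shift}
Let $p\ne0$ have at most $s$ monomials and individual degree at most $d$. Assume that $p$ is multilinear or that $N\ge2\log s$. Then every monomial of $\init_\omega(p(\one+\x))$ has support size at most $\log s$.
\end{lemma}
\begin{proof}
Call a total order $\prec$ on exponent vectors {\em admissible} if it is compatible with addition and refines the order by weight. Since the weights are positive, $0$ is its least element. Let $e$ be the $\prec$-least monomial of $p(\one+\x)$. We claim that $\abs{\supp(e)}\le\log s$.

Let $\partial^{(a)}$ be the Hasse derivative, $\partial^{(a)}\x^b=\prod_i\binom{b_i}{a_i}\cdot\x^{b-a}$. It commutes with shifts. The operator $\x^a\partial^{(a)}$ multiplies each monomial by a scalar. Hence all the polynomials $p_a=\x^a\partial^{(a)}p$ lie in the span of $\Mon(p)$, which has dimension at most $s$.

For $V\subseteq\supp(e)$, let $a$ agree with $e$ on $V$ and be zero elsewhere. Then
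\[
p_a(\one+\x)=(\one+\x)^a\cdot\partial^{(a)}\bigl(p(\one+\x)\bigr).
\]
Since $\prod_i\binom{e_i}{a_i}=1$, the least monomial of this polynomial is $e-a$. Different sets $V$ give different least monomials. So we have $2^{\abs{\supp(e)}}$ linearly independent polynomials $p_a$, and the claim follows.

Suppose that $p$ is multilinear, and let $e$ be any minimum-weight monomial of $p(\one+\x)$. Order vectors $b$ first by weight, then by $\sum_{i\notin\supp(e)}b_i-\sum_{i\in\supp(e)}b_i$, and then lexicographically. This order is admissible and makes $e$ least. So the claim applies to $e$.

Now suppose that $N\ge2\log s$. Among the minimum-weight monomials of $p(\one+\x)$, consider the lexicographically first and the lexicographically last. Each is least for an admissible order, so each has support size at most $\log s$. They have equal weight and differ in at most $N$ coordinates. By Lemma~\ref{lem:weights} they coincide, and there is no other monomial of minimum weight.
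\end{proof}

\section{Hitting set for multilinear read-$k$ programs: Theorem~\ref{thm:ml}}

In this section $d=1$. We fix a read-$k$ schedule $\sigma$ and the parameters
\[
\gamma=\frac1{2\cdot4^k},\qquad q=\ceil{\gamma^{-1}\ln(2n)},\qquad K=w^{4k^2},\qquad M=K^q,\qquad C=nMq,
\]
\[
N=\ceil{16\,q(q+3)\ln C\cdot\log(n+1)}.
\]
Thus $(1-\gamma)^q\le1/(2n)$ and $N=2^{O(k)}\log^4n\log w$. Also $N\ge\max(8,2k)$. Our goal is the following bound.

\begin{lemma}[Few monomials]\label{lem:count}
Let $g$ be a nonzero narrow multilinear polynomial of degree at most $m$. If $\Mon(g)$ is $N$-separated, then $\abs{\Mon(g)}\le2^{1+m/4}$.
\end{lemma}

Let $X=\Mon(g)$. For $x\in X$ and $Z\subseteq[n]$, define the {\em list}
\[
X[x,Z]=\{y\in X\mid y\text{ agrees with }x\text{ outside }Z\}.
\]
It consists of the candidates for $x$ when the coordinates in $Z$ are hidden. For fixed $Z$, the lists partition $X$. We call the list {\em trivial} if it equals $\{x\}$. This is always the case when $\abs Z\le N$.

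\medskip\noindent{\bf Proof Idea.}
We hide larger and larger sets $S$, while revealing a slowly growing random set $T$. We maintain that $X[x,S\setminus T]$ is trivial for almost every $x$. By the rank bound, a long list for $S$ contains a noticeable fraction of points that have a nontrivial list for a smaller set. Such points are rare by induction, so long lists are rare. A short list consists of points that are far from each other, and a few fresh random coordinates tell them apart.

\subsection{Separated sets of variables}

\begin{lemma}[Cover]\label{lem:cover}
Let $S\subseteq[n]$ with $\abs S\ge2k$. There are pairs $(A_1,B_1),\dots,(A_q,B_q)$ of disjoint subsets of $S$ such that
\begin{enumerate}
\item[(i)] $A_1\cup\dots\cup A_q=S$,
\item[(ii)] $\abs{B_a}\ge\gamma\abs S$ for all $a$, and
\item[(iii)] $4k^2$ cuts separate $A_a$ from $B_a$, for all $a$.
\end{enumerate}
\end{lemma}
\begin{proof}
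Let $b=\lfloor\abs S/(2k)\rfloor$, so that $b\ge\abs S/(4k)$. The schedule has at most $k\abs S$ occurrences of indices from $S$. Cut it into at most $4k^2$ intervals, called blocks, each with at most $b$ such occurrences. An index $i\in S$ lies in at most $k$ blocks, and these contain at most $kb\le\abs S/2$ indices of $S$. So at least $\abs S/2$ indices of $S$ share no block with $i$.

For a set $J$ of blocks, let $A_J$ consist of the indices of $S$ that occur only in blocks of $J$. Let $B_J$ consist of the indices of $S$ that occur in no block of $J$. Such a pair satisfies (iii).

Choose $J$ uniformly at random. If $i,i'\in S$ share no block, then $i\in A_J$ and $i'\in B_J$ with probability at least $4^{-k}$. Therefore, for every nonempty $U\subseteq S$,
\[
\mathbb E\bigl[\abs{A_J\cap U}\cdot\abs{B_J}\bigr]\ge\gamma\abs U\abs S .
\]
So some $J$ has both $\abs{A_J\cap U}\ge\gamma\abs U$ and $\abs{B_J}\ge\gamma\abs S$. Apply this repeatedly, with $U$ the set of indices not yet covered. After $q$ steps, at most $n(1-\gamma)^q<1$ indices remain. If the process ends earlier, repeat a pair.
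\end{proof}

\subsection{Long lists are rare}

\begin{lemma}[Long lists]\label{lem:long}
Let $S$ and $(A_a,B_a)$ be as in Lemma~\ref{lem:cover}, and let $Z\subseteq S$. For uniformly random $x\in X$,
\[
\Pr\bigl[\,\abs{X[x,Z]}>M\,\bigr]\le nM\sum_{a=1}^q\Pr\bigl[\,X[x,Z\setminus B_a]\text{ is nontrivial}\,\bigr].
\]
\end{lemma}
\begin{proof}
Call $y\in X$ {\em special} if $X[y,Z\setminus B_a]$ is nontrivial for some $a$. It suffices to show that every list $Y=X[x,Z]$ with $\abs Y>M$ contains at least $\abs Y/(nM)$ special points.

First, let $Y'$ be the intersection of $Y$ with a subcube, and suppose $\abs{Y'}>M=K^q$. We claim that $Y'$ contains two special points. The points of $Y'$ agree outside $S$, and the sets $A_a$ cover $S$. So for some $a$, these points have more than $K$ distinct restrictions to $A_a$. The set $Y'$ is itself the intersection of $X$ with a subcube. By Lemma~\ref{lem:narrow}(c), it is the set of monomials of a narrow polynomial, whose rank for $(A_a,B_a)$ is at most $K$. By Observation~\ref{obs:collide}, two distinct points of $Y'$ agree on $B_a$. They differ only inside $Z\setminus B_a$, so both are special.

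Now consider the binary tree whose nodes at depth $i$ are the nonempty sets obtained from $Y$ by fixing the first $i$ coordinates. Call a node {\em heavy} if it has more than $M$ points, and {\em light} otherwise. The root is heavy, and all nodes at depth $n$ are light.

Let $h$ be the number of heavy nodes with no heavy child. These nodes are pairwise disjoint, so $Y$ has at least $2h$ special points by the claim. Every heavy node lies on the path from the root to one of these $h$ nodes. Hence there are at most $nh$ heavy nodes. Every point of $Y$ lies in a light child of a heavy node, so $\abs Y\le2M\cdot nh$. This gives $2h\ge\abs Y/(nM)$.
\end{proof}

\subsection{Isolating a random monomial}

\begin{proof}[Proof of Lemma~\ref{lem:count}]
Put $p=(q+3)\ln C/N$. By the choice of $N$,
\begin{equation}\label{eq:p}
pq\le\frac1{16\log(n+1)} .
\end{equation}
Let $T_0=\emptyset$. Obtain $T_{j+1}$ from $T_j$ by adding each coordinate independently with probability $p$. Let $x$ be uniform in $X$ and independent of these sets. Define
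\[
\varepsilon_0=0,\qquad\varepsilon_{j+1}=C\varepsilon_j+Me^{-pN}.
\]
We claim that for every $j\ge0$ and every $S\subseteq[n]$ with $\abs S\le(1-\gamma)^{-j}N$,
\begin{equation}\label{eq:inv}
\Pr\bigl[\,X[x,S\setminus T_j]\text{ is nontrivial}\,\bigr]\le\varepsilon_j .
\end{equation}

{\em Base case.} If $\abs S\le N$, the probability is zero for every $j$, because $X$ is $N$-separated. This covers $j=0$.

{\em Induction step.} Let $N<\abs S\le(1-\gamma)^{-(j+1)}N$, and take the pairs $(A_a,B_a)$ from Lemma~\ref{lem:cover}. Each set $S\setminus B_a$ has size at most $(1-\gamma)^{-j}N$, so \eqref{eq:inv} holds for it with index $j$. Apply Lemma~\ref{lem:long} with $Z=S\setminus T_j$, and average over $T_j$. We get
\[
\Pr\bigl[\,\abs{X[x,S\setminus T_j]}>M\,\bigr]\le nMq\,\varepsilon_j=C\varepsilon_j .
\]
Now fix $x$ and $T_j$ for which this list has at most $M$ points. Each point $y\ne x$ of the list differs from $x$ in more than $N$ coordinates. It stays in $X[x,S\setminus T_{j+1}]$ only if none of these coordinates is added, which has probability at most $e^{-pN}$. A union bound over $y$ gives \eqref{eq:inv} with index $j+1$.

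{\em Counting.} The claim applies to $S=[n]$ and $j=q$. Since $C\ge2$ and $M\le C$,
\[
\varepsilon_q\le MC^qe^{-pN}\le C^{q+1}C^{-(q+3)}\le\tfrac14 .
\]
So with probability at least $3/4$, no other point of $X$ agrees with $x$ on $T_q$.

The expected size of $\supp(x)\cap T_q$ is at most $pqm$. Let $\ell=m/(4\log(n+1))$. By \eqref{eq:p} and Markov's inequality, this size is at most $\ell$ with probability at least $3/4$.

Hence there is a fixed set $T$ for which at least half of the points $x\in X$ have both properties. For these points, the sets $\supp(x)\cap T$ are distinct and have size at most $\ell$. There are at most $(n+1)^\ell=2^{m/4}$ such sets. Thus $\abs X\le2^{1+m/4}$.
\end{proof}

\begin{reptheorem}{thm:ml}
Over any field, there is a $w^{2^{O(k)}\log^6 n}$-time hitting-set for the $n$-variate multilinear polynomials computed by width-$w$ read-$k$ oblivious ABPs of unknown order.
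\end{reptheorem}
\begin{proof}
Let $f\ne0$ be such a polynomial. It is narrow by Lemma~\ref{lem:narrow}(a). Consider the sequence \eqref{eq:seq}, and let $m_j=\deg g_j$. We have $m_1\le n$. Lemmas~\ref{lem:count} and~\ref{lem:shift} give
\[
m_{j+1}\le\log\abs{\Mon(g_j)}\le1+m_j/4 .
\]
This is at most $m_j/2$ whenever $m_j\ge4$. So $m_j<4$ for some $j\le R:=\ceil{\log n}+1$. Any two monomials of this $g_j$ differ in at most $6\le N$ coordinates, so $g_j$ is a single term.

Lemma~\ref{lem:gen} now gives a hitting-set of size $n^{O(N\log n)}=w^{2^{O(k)}\log^6n}$. The numbers $N$ and $R$ depend only on $n$, $k$ and $w$. Hence the same set works for every schedule.
\end{proof}

\subsection{Two consequences}\label{sec:cor}

We use two standard constructions, both of which concatenate the schedules. The product of two oblivious ABPs is computed by running one after the other, and its width is the larger of the two widths. Their sum is computed by block-diagonal matrices, padded with identities, and the widths add up.

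\begin{corollary}
The multilinear polynomials computed by $n$-variate formulas in which each variable labels at most $k$ leaves have a $2^{2^{O(k)}\log^7n}$-time hitting-set.
\end{corollary}
\begin{proof}
After simplifying constant subformulas, we have a binary tree with at most $kn$ leaves, in which each node may also apply a map $z\mapsto\alpha z+\beta$. Such a map raises the width by at most one. The two constructions therefore give a read-$k$ oblivious ABP of width $O(kn)$. Apply Theorem~\ref{thm:ml}.
\end{proof}

A boolean branching program is {\em read-once} if no path tests a variable twice. Different paths may use different orders. We say that it {\em fits} a schedule $\sigma$ if the sequence of tests along each path is a subsequence of $\sigma$.

\begin{corollary}
Suppose that two boolean read-once branching programs of size at most $s$ each fit some read-$k$ schedule, which need not be given. Then their equivalence can be decided deterministically in time $s^{2^{O(k)}\log^6n}$.
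\end{corollary}
\begin{proof}
As in \cite{BCW80}, label the two edges leaving a test of $x_i$ by $1-x_i$ and $x_i$, and sum the products along the accepting paths. This gives the unique multilinear polynomial that agrees with the program on $\{0,1\}^n$. It can be evaluated in polynomial time.

It is also computed by an oblivious ABP whose states are the nodes of the program. The layer for an occurrence of $i$ in the schedule moves each node that tests $x_i$ to its two children, and leaves all other nodes in place. The difference of the two polynomials is thus multilinear and has a read-$2k$ oblivious ABP of width at most $2s$. Apply Theorem~\ref{thm:ml} over $\F_2$.
\end{proof}

\section{Hitting set for arbitrary degree: Theorem~\ref{thm:gen}}

Lemma~\ref{lem:narrow}(c) is no longer available, so we will apply the rank bound only to the polynomials $g_j$ themselves. Put
\[
b=\ceil{3n^{1-1/k}},\qquad\kappa=\ceil{2k\log w},\qquad\beta=2\kappa b,\qquad N=2k\beta .
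\]
If $n^{1/k}<3$, then $N>n$ and $g_1$ is already a single term. So we assume $n^{1/k}\ge3$.

Cut the schedule into consecutive intervals of length $2^{j-1}b$, the last possibly shorter, and call them {\em $j$-blocks}. A $(j+1)$-block is a union of at most two $j$-blocks. Group the variables according to the set of $j$-blocks in which they are read, and call the groups {\em $j$-cells}.

\begin{observation}\label{obs:cells}
The variables read in any one $j$-block lie in at most $b$ different $j$-cells.
\end{observation}
\begin{proof}
Let $\theta=n^{1/k}/3\ge1$. Besides the given block, there are at most $kn/b\le k\theta$ other $j$-blocks. A cell read in the given block is determined by choosing at most $k-1$ of them. The number of choices is at most
\[
\sum_{i=0}^{k-1}\frac{(k\theta)^i}{i!}\le e^k\theta^{k-1}=e\,(e/3)^{k-1}\,n^{1-1/k}\le b .\qedhere
\]
\end{proof}

The next lemma is the doubling step of basis isolation, with the short lists attached to cells.

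\begin{lemma}[Doubling]\label{lem:double}
For every $j\ge1$, every monomial of $g_j$ involves at most $\beta$ of the variables read in any one $j$-block.
\end{lemma}
\begin{proof}
A $1$-block reads at most $b\le\beta$ variables, so the statement holds for $j=1$. Assume it for $j$.

Let $A$ be a $j$-cell, and let $J$ be the set of at most $k$ blocks in which it is read. Let $B$ be the set of variables read in no block of $J$. Cutting at the two ends of each block of $J$ separates $A$ from $B$. So $\rank_{A,B}(g_j)\le w^{2k}$.

By the hypothesis, a monomial of $g_j$ involves at most $k\beta$ variables outside $B$. Two monomials that agree on $B$ thus differ in at most $2k\beta=N$ coordinates, and so they are equal. By Observation~\ref{obs:collide}, the monomials of $g_j$ have at most $w^{2k}\le2^\kappa$ distinct restrictions to $A$. Let $W$ be the span of these restrictions.

Shift the variables outside $A$ first, and collect terms by their monomials. This gives
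\[
g_j(\one+\x)=\sum_z\x^z\,p_z(\one+\x_A),\qquad p_z\in W,
\]
where $z$ ranges over the monomials in the variables outside $A$. Take a monomial of $g_{j+1}$, and let $z$ be its part outside $A$. Its part inside $A$ has minimum weight in $p_z(\one+\x_A)$. Since $p_z$ has at most $2^\kappa$ monomials and $N\ge2\kappa$, Lemma~\ref{lem:shift} shows that this part has support size at most $\kappa$.

So each monomial of $g_{j+1}$ involves at most $\kappa$ variables of each $j$-cell. By Observation~\ref{obs:cells}, the variables read in a $(j+1)$-block lie in at most $2b$ such cells. The monomial involves at most $2b\kappa=\beta$ of these variables.
\end{proof}

\begin{reptheorem}{thm:gen}
Over any field, there is an $(nd)^{O(k^2n^{1-1/k}\log(kn)\log w)}$-time hitting-set for the $n$-variate polynomials of individual degree at most $d$ computed by width-$w$ read-$k$ oblivious ABPs of unknown order.
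\end{reptheorem}
\begin{proof}
Let $R=\ceil{\log(kn)}+1$. The whole schedule is a single $R$-block. By Lemma~\ref{lem:double}, every monomial of $g_R$ has support size at most $\beta\le N/2$. Since $\Mon(g_R)$ is $N$-separated, $g_R$ is a single term. Now apply Lemma~\ref{lem:gen} with $N=O(k^2n^{1-1/k}\log w)$. Neither $N$ nor $R$ depends on the schedule.
\end{proof}

\section{Discussion}\label{sec:disc}

The main question left open is whether Theorem~\ref{thm:ml} holds for higher individual degree, even for degree two. The obstacle is Lemma~\ref{lem:narrow}(c). Fixing an exponent to its smallest or largest value takes an initial form, but fixing it to an intermediate value does not. Doing so for many variables couples their different reads, and the rank bound is lost.

The dependence on $k$ comes from Lemma~\ref{lem:cover}. It makes Theorem~\ref{thm:ml} trivial once $k$ exceeds a constant multiple of $\log n$. Covering all $k$ would give superpolynomial lower bounds for multilinear ABPs, which are not known; see \cite{Kus26} for a barrier.

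We have not tried to optimize the power of $\log n$. It would be interesting to know whether multilinear read-twice programs have a polynomial time whitebox test.

\end{document}
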